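\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\HH{\mathbf{H}}
\newcommand\II{\mathbf{I}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Upp{\operatorname{Upp}}
\newcommand\KL{\operatorname{KL}}
\newcommand\TV{\operatorname{TV}}
\newcommand\supp{\operatorname{supp}}
\newcommand\rad{\operatorname{rad}}

\begin{document}
\title[Solvable linear approximate groups]{Solvable linear approximate groups: an exponent independent of the dimension}
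\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $K$-approximate group of complex upper-triangular matrices of any size is covered by $K^C$ cosets of a nilpotent group with first Betti number $O(\log K)$, where $C$ is absolute. For a general solvable subgroup of $\GL_n(\C)$ the bound is $C^nK^C$. Earlier bounds had the form $K^{C_n}$. The method also applies to all groups with nilpotent commutator subgroup, and shows that for an arbitrary complex linear group the exponent depends only on the largest simple factor of the Zariski closure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the way in which the structure theory of linear approximate groups depends on the dimension. Our starting point is the work of Breuillard and Green \cite{bg} on the solvable case. We first fix the terminology, which comes from Tao \cite{tao-product,tao-solvable}.

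\begin{definition}[Approximate groups]
A finite subset $A$ of a group is a \emph{$K$-approximate group} if $1\in A=A^{-1}$ and $A^2$ is covered by at most $K$ left translates of $A$.
\end{definition}

\begin{definition}[Control]
A set $A$ is \emph{$L$-controlled} by a set $B$ if $|B|\leq L|A|$ and $A\subseteq XB\cap BX$ for some set $X$ with $|X|\leq L$.
\end{definition}

Throughout, $K\geq 2$. The letter $C$ and the constants implied by $\ll$ and $O(\cdot)$ are absolute unless they carry subscripts, and may change from line to line. We write $\Upp_n(\C)$ for the group of invertible upper-triangular matrices, and $b_1(N)$ for the torsion-free rank of the abelianisation of a finitely generated group $N$. For nilpotent $N$, this is the least number of elements generating a subgroup of finite index.

\medskip
\textsc{Earlier work.} The main theorem of \cite{bg} states that a $K$-approximate subgroup of a solvable subgroup of $\GL_n(\C)$ is $K^{C_n}$-controlled by a $K^{C_n}$-approximate group which generates a nilpotent group. Breuillard, Green and Tao \cite{bgt-linear} removed the solvability hypothesis (see also Pyber and Szab\'o \cite{ps}). Gill and Helfgott \cite{gh} treated solvable groups over $\F_p$, and Eberhard, Murphy, Pyber and Szab\'o \cite{emps} treated all linear groups over all fields. In each of these results the exponent of $K$ depends on $n$. Tao's theorem on solvable groups \cite{tao-solvable} and the general structure theorem \cite{bgt-structure} involve no matrices, but the bounds in the former are far from polynomial and the latter gives no explicit covering bound.

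\medskip
\textsc{Results.} We show that in the solvable case the exponent is absolute.

\begin{theorem}\label{main}
Let $G\leq\GL_n(\C)$ be solvable, and let $A\subseteq G$ be a $K$-approximate group. Then there is a finitely generated nilpotent group $N\leq G$ such that
\begin{enumerate}
\item $A$ is covered by $C^nK^C$ left cosets of $N$, and is $C^nK^C$-controlled by the $K^3$-approximate group $A^2\cap N$;
\item $N$ lies in a conjugate of $\Upp_n(\C)$, has step at most $\max(1,n-1)$, and satisfies $b_1(N)\leq C\log K$.
\end{enumerate}
If $G\leq\Upp_n(\C)$, the factors $C^n$ may be omitted.
\end{theorem}

\emph{Remarks.} The exponential factor is needed for general solvable $G$, since every nilpotent subgroup of the finite group $A=S_3^m\leq\GL_{2m}(\C)$ has index at least $2^m$. Large boxes in $\Z^d$ show that the bound on $b_1(N)$ has the right order. For comparison, the rank bound which accompanies the polynomial covering in \cite[\S1.1]{emps} is $K^{O_n(1)}$.

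In \cite{emps} the nilpotent group can also be chosen normal in $\langle A\rangle$, at the expense of the rank bound. Normality is incompatible with bounds independent of $n$. Indeed, $\{0,\pm e_1,\dots,\pm e_r\}\cdot\{\pm1\}^r$ is a $(2r+1)$-approximate group generating $\Z^r\rtimes\{\pm1\}^r\leq\Upp_{r+1}(\C)$. Every nilpotent normal subgroup of this group lies in $\Z^r$, so $2^r$ cosets would be needed.

We shall deduce Theorem \ref{main} from a result in which linearity plays no part.

\begin{theorem}\label{abstract}
Let $G$ be any group for which $[G,G]$ is nilpotent, and let $A\subseteq G$ be a $K$-approximate group. Then $A$ is covered by $K^C$ left cosets of a finitely generated finite-by-nilpotent group $N\leq G$ with $b_1(N)\leq C\log K$. If $[G,G]$ is torsion-free then $N$ is nilpotent.
\end{theorem}

\emph{Remarks.} The constant does not depend on the step of $[G,G]$. The theorem applies to all metabelian groups, and to triangular groups over any commutative ring. It fails for virtually abelian groups: the example $\Z^n\rtimes S_n$ of Eberhard, based on one of Breuillard and Tointon, requires $K^{c\log\log K}$ cosets \cite[\S3.1]{emps}. Unlike \cite{bgt-structure}, we neither bound the step in terms of $K$ nor place the finite normal subgroup inside a bounded power of $A$.

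Our last result contains the theorem of \cite{bgt-linear} on $\GL_n(\C)$ as the case $\rho=n^2$. Its proof uses that theorem in dimension at most $\rho$.

\begin{theorem}\label{general}
Let $G\leq\GL_n(\C)$ be any group, and let $\mathfrak g$ be the Lie algebra of its Zariski closure. Suppose that every simple factor of $\mathfrak g/\rad\mathfrak g$ has dimension at most $\rho$. Then conclusions \textup{(1)} and \textup{(2)} of Theorem \ref{main} hold for every $K$-approximate group $A\subseteq G$, with $C_nK^{C_\rho}$ in place of $C^nK^C$.
\end{theorem}

We do not know whether $C_\rho$ can be taken to be absolute.

\medskip
\textsc{The method.} The induction in \cite{bg} deals with the ratios of diagonal entries one at a time, losing a power of $K$ at each application of a sum-product theorem. We deal with all the relevant characters at once. First we find a large set $B\subseteq A^2$ which is not concentrated on any proper subgroup of $\langle B\rangle$. A random commutator of elements of $B$ then detects each character with probability bounded below. A sum-product theorem in a product of arbitrarily many fields bounds the joint entropy of the characters detected by any one commutator, and Shearer's inequality combines these bounds.

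\section{Preliminaries from combinatorics and entropy}

The first lemma is standard.

\begin{lemma}[Intersections with subgroups]\label{intersect}
Let $A$ be a $K$-approximate group, $H$ a subgroup of the ambient group, and $m\geq1$.
\begin{enumerate}
\item $A^m\cap H$ is covered by $K^{m-1}$ sets $h(A^2\cap H)$ with $h\in H$. In particular $A^2\cap H$ is a $K^3$-approximate group.
\item If a left coset of $H$ contains at least $|A|/L$ elements of $A^m$, then $A$ is covered by $K^{2m+1}L$ left translates of $A^2\cap H$, and is $2K^{2m+1}L$-controlled by this set.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $A^m$ is covered by $K^{m-1}$ translates $xA$, and if $h\in xA\cap H$ then $xA\cap H\subseteq h(A^2\cap H)$. This gives (1). In (2) we have $|A^{2m}\cap H|\geq|A|/L$, so $|A^2\cap H|\geq K^{1-2m}|A|/L$. Let $X\subseteq A$ represent the left cosets of $H$ which meet $A$. Then $|X||A^2\cap H|\leq|A^3|\leq K^2|A|$ and $A\subseteq X(A^2\cap H)$. Taking inverses gives $A\subseteq(A^2\cap H)X^{-1}$.
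\end{proof}

For finite sets $B_1,\dots,B_4$ in a group, let $E(B_1,B_2,B_3,B_4)$ count the solutions of $b_1^{-1}b_2b_3^{-1}b_4=1$ with $b_j\in B_j$. The energy $E(B):=E(B,B,B,B)$ is unchanged by left translation and is at most $|B|^3$. Two applications of Cauchy--Schwarz, using the equivalence of $a^{-1}b=c^{-1}d$ and $ca^{-1}=db^{-1}$, give
\begin{equation}\label{holder}
E(B_1,B_2,B_3,B_4)\leq\prod_{j=1}^4E(B_j)^{1/4}.
\end{equation}
If $A$ is a $K$-approximate group then $E(A)\geq|A|^4/|A^2|\geq|A|^3/K$. The extremal choice in the next proof is in the spirit of Shkredov's connected sets \cite{shkredov} and of Petridis's argument \cite{petridis}.

\begin{lemma}[Non-concentration on subgroups]\label{nonconc}
Let $A$ be a $K$-approximate group and put $\kappa_0=11^{-4}$. There is a set $B\subseteq A^2$ with $1\in B$ and $|B|\geq K^{-2}|A|$ such that $|B\setminus H|\geq\kappa_0|B|$ for every proper subgroup $H$ of $\langle B\rangle$.
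\end{lemma}

\begin{proof}
Choose a non-empty $B\subseteq A$ maximising $E(B)/|B|^{5/2}$. Then
\[|B|^{1/2}\geq E(B)/|B|^{5/2}\geq E(A)/|A|^{5/2}\geq|A|^{1/2}/K.\]
Translate $B$ on the left so that $1\in B\subseteq A^2$. Every subset of $B$ of relative density $\alpha$ has energy at most $\alpha^{5/2}E(B)$.

Let $H$ be a proper subgroup of $\langle B\rangle$ and let $\delta=|B\setminus H|/|B|>0$. Splitting each variable between $B\cap H$ and $B\setminus H$ expresses $E(B)$ as a sum of sixteen terms. The four terms with exactly one variable outside $H$ vanish. Bounding the others by \eqref{holder} gives
\[1\leq(1-\delta)^{5/2}+11\delta^{5/4}\leq1-\delta+11\delta^{5/4},\]
and so $\delta\geq11^{-4}$.
\end{proof}

We turn to entropy. All random variables take finitely many values. We write $\HH$ for Shannon entropy, $\II$ for mutual information, and $\KL$ and $\TV$ for the relative entropy and total variation distance of two laws. Given the laws of $X$ and $Y$ on a group, take $X,Y$ independent and put
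\[D(X,Y)=\HH(XY)-\tfrac12\HH(X)-\tfrac12\HH(Y).\]
Since $\HH(XY)\geq\max(\HH(X),\HH(Y))$, each of the quantities
\begin{equation}\label{basic}
\HH(XY)-\HH(X),\qquad\HH(XY)-\HH(Y),\qquad|\HH(X)-\HH(Y)|
\end{equation}
lies between $0$ and $2D(X,Y)$. In an additive group, $d(X,Y):=D(X,-Y)$ is the entropic Ruzsa distance. It is symmetric and obeys the triangle inequality (see \cite{gmt}); that is, for independent variables,
\begin{equation}\label{triangle}
\HH(X-Z)\leq\HH(X-Y)+\HH(Y-Z)-\HH(Y).
\end{equation}
We also use Shearer's inequality \cite{cgfs} in the following form. If $Y=(Y_1,\dots,Y_r)$, and $S\subseteq\{1,\dots,r\}$ is an independent random set containing each index with probability at least $\alpha$, then $\alpha\HH(Y)\leq\E_S\HH(Y_S)$.

Let $U$ be a random variable in a field $k$. For a $k$-valued variable $W$ and for $a\in k$, define
\[\theta_U(W)=\HH(U+W)-\HH(U)=\II(W;U+W),\qquad\|a\|_U=\theta_U(-aU').\]
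Here $W$ and the copy $U'$ of $U$ are taken independent of $U$. Thus $\|a\|_U=d(U,aU)$ for $a\neq0$. We drop the subscript when $U$ is clear.

\begin{lemma}[Ruzsa calculus]\label{calculus}
Let $W,W_1,W_2$ be $k$-valued, where $W_1,W_2$ may be dependent, and let $a,b\in k$.
\begin{enumerate}
\item $\theta(W_1-W_2)\leq\theta(W_1)+\theta(W_2)+\|1\|$.
\item $\|a-b\|\leq\|a\|+\|b\|+\|1\|$. In particular $\|2\|\leq4\|1\|$.
\item If $a,b\neq0$ then $\|a/b\|\leq\|a\|+\|b\|$. In particular $\|1\|\leq2\|a\|$.
\item If $a\neq0$ then $\theta(W/a)\leq\|a\|+\theta(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_1,U_2$ be copies of $U$, independent of each other and of $(W_1,W_2)$. By data processing and subadditivity,
\begin{align*}
\HH(U_1-U_2+W_1-W_2)-\HH(U_1-U_2)&\leq\II(W_1,W_2;U_1+W_1,U_2+W_2)\\
&\leq\theta(W_1)+\theta(W_2).
\end{align*}
The left side is at least $\theta(W_1-W_2)-\|1\|$, which proves (1). For (2) take $W_1=-aU'$ and $W_2=-bU'$; the last claim follows from $-1=0-1$ and $2=1-(-1)$. Part (3) is the triangle inequality for $\|a/b\|=d(bU,aU)$. For (4), note that $\HH(U+W/a)=\HH(aU+W)$ and apply \eqref{triangle} to $aU,U',-W$.
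\end{proof}

The bound on $b_1(N)$, and nothing else, rests on the theorem of Gowers, Green, Manners and Tao \cite[Theorem 1.8]{ggmt}. This states that for any $\F_2^m$-valued $X,Y$ there is a subspace $W$ with
\begin{equation}\label{pfr}
d(X,U_W)+d(Y,U_W)\leq11\,d(X,Y),
\end{equation}
where $U_W$ is uniform on $W$. Green, Manners and Tao \cite{gmt} showed how such an estimate yields the weak polynomial Freiman--Ruzsa theorem in $\Z^d$. The next proof adapts their argument to non-abelian groups.

\begin{lemma}[Logarithmic Betti number]\label{betti}
Let $A$ be a finite non-empty subset of any group, with $|A^2|\leq K|A|$. There is a finitely generated $N\leq\langle A\rangle$ with $b_1(N)\leq24\log_2K$, some left coset of which contains at least $K^{-44}|A|$ elements of $A$.
\end{lemma}

\begin{proof}
Choose non-empty $B,B'\subseteq A$ to minimise $D(X,Y)-\frac1{44}\log(|B||B'|)$, where $X,Y$ are uniform on $B,B'$. Comparison with $(A,A)$ gives $D(X,Y)\leq\log K$ and $|B|\geq K^{-44}|A|$. Translate $B$ on the left and $B'$ on the right so that both contain $1$. This does not affect $D$ for any pair of subsets. Let $N$ be generated by the two translated sets.

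For a homomorphism $\psi$ on $N$ we have $\HH(XY)\geq\HH(\psi(XY))+\HH(XY\mid\psi X,\psi Y)$. Hence
\begin{equation}\label{fibring}
D(X,Y)\geq D(\psi X,\psi Y)+\E_{x,y}D\big((X\mid\psi X=x),(Y\mid\psi Y=y)\big).
\end{equation}
Put $s(\psi)=\HH(\psi X)+\HH(\psi Y)$. By minimality, the last term in \eqref{fibring} is at least $D(X,Y)-s(\psi)/44$. Therefore $D(\psi X,\psi Y)\leq s(\psi)/44$.

We claim that $m\log2\leq\frac32s(\psi)$ for every surjection $\psi:N\to\F_2^m$. We may assume $m\geq1$, and then $s(\psi)>0$. By \eqref{pfr} there is $W$ with $d(\psi X,U_W)+d(\psi Y,U_W)\leq s(\psi)/4$. Let $\psi'$ be $\psi$ modulo $W$, so that $\HH(\psi'X)=\HH(\psi X+U_W)-\log|W|$, and likewise for $Y$. By \eqref{basic}, $\log|W|\leq\frac34s(\psi)$ and $s(\psi')\leq\frac12s(\psi)$. In particular $W\neq0$, and the claim follows by induction on $m$.

Now take a surjection $\pi:N\to\Z^m$ with $m=b_1(N)$, and put $U=\pi X$. By \eqref{triangle} and \eqref{fibring}, $d(U,U)\leq2\log K$. Regard $\Z^m$ as an additive subgroup of $\C$. Since $U-2U'$ determines $U$ modulo $2\Z^m$, Lemma \ref{calculus} gives
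\[\HH(U\bmod2)\leq\HH(U-2U')-\HH(U')=\|2\|_U\leq8\log K.\]
The same holds for $\pi Y$. The claim, applied to $\pi$ modulo $2$, gives $m\log2\leq24\log K$.
\end{proof}

\section{A sum-product theorem in products of fields}

Chang \cite{chang} proved a dimension-free lower bound for $|A+A|+|AA|$ when $A\subseteq\C^r$. We need an asymmetric statement, in which the additive set may be arbitrarily large compared with the set of multipliers.

\begin{proposition}[Sum-product in $k_1\times\dots\times k_r$]\label{sumproduct}
Let $R=k_1\times\dots\times k_r$ be a product of fields. Let $V=-V\subseteq R$ and $T\subseteq R^\times$ be finite non-empty sets with $1\in T$ and $|V+TV|\leq L|V|$. Let $Y$ be a $T$-valued random variable and let $0<\kappa\leq1$. Suppose that, whenever $k_i$ has positive characteristic, $Y_i$ has infinite multiplicative order with probability at least $\kappa$. Then
\[\HH(Yv)\ll\kappa^{-1}\log L\qquad\text{for every }v\in V.\]
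\end{proposition}

For $R=\C^r$ this says that $|Tv|\leq L^C$ for every $v\in V$. We first prove two estimates in a single field. They will be summed over the coordinates, so they must not contain additive constants. Write $p(U)=1-\max_u\PP(U=u)$. The first estimate is related to the results on very small entropic doubling in \cite{gmt}.

\begin{lemma}[Concentrated variables]\label{thin}
There is an absolute $\varepsilon\in(0,\frac1{10}]$ such that $\HH(U)\leq2d(U,U)$ whenever $p(U)\leq2\varepsilon$.
\end{lemma}

\begin{proof}
Translate so that $p:=p(U)=\PP(U\neq0)$; we may assume $p>0$. Let $U^*$ be $U$ conditioned to be non-zero, and let $h$ be the binary entropy function. Then $\HH(U)=h(p)+p\HH(U^*)$.

Put $Z=U-U'$ and $\omega=(1_{U\neq0},1_{U'\neq0})$. We have $\HH(Z\mid\omega)\geq(2p-p^2)\HH(U^*)$. Also $q:=\PP(Z\neq0)$ lies between $2p(1-p)$ and $2p$, and
\[\II(Z;\omega)\geq\II(1_{Z\neq0};\omega)\geq h(q)-p^2\log2.\]
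The right side is $(2+o(1))h(p)$ as $p\to0$. Adding the two estimates gives $\HH(Z)\geq\frac32\HH(U)$ for small $p$, as required.
\end{proof}

Fix this $\varepsilon$. The second estimate is an entropic form of the pivot argument, which goes back to Bourgain, Katz and Tao \cite{bkt} and was developed for groups by Helfgott \cite{helfgott}.

\begin{lemma}[Spread variables]\label{thick}
Let $U$ take values in a field $k$, with $p(U)\geq\varepsilon/2$, and let $\lambda\in k^\times$ have infinite order. Then for every $k^\times$-valued variable $W$,
\[\HH(W)\ll\|\lambda\|+\E_{t\sim W}\|t\|+\E_{u\sim U}\,\theta(uW).\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{gap}
\|\lambda\|\geq\varepsilon/100.
\end{equation}
Suppose not. With $Z=U-\lambda U'$ we have $\E_{u\sim U}\KL(U-\lambda u\,\|\,Z)=\|\lambda\|$. By the inequalities of Pinsker and Markov, the set
\[S_0=\{u\in\supp U:\TV(U-\lambda u,Z)\leq\tfrac1{10}\}\]
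satisfies $\PP(U\notin S_0)\leq50\|\lambda\|<\varepsilon/2\leq\frac1{20}$. In particular $|S_0|\geq2$. If $z\in\lambda(S_0-S_0)$ then $\TV(U,U+z)\leq\frac15$, so $\PP(U+z\in S_0)\geq\frac34$. With positive probability both $U$ and $U+z$ therefore lie in $S_0$, whence $z\in S_0-S_0$. The finite set $S_0-S_0\neq\{0\}$ is thus closed under multiplication by $\lambda$. This is impossible, and \eqref{gap} follows.

Put $f=\E_u\theta(uW)$. Assume for now that $W$ is not constant and that $\|t\|\leq m$ for all $t\in\supp W$. The set $S=\{u\in\supp U:\theta(uW)\leq4f/\varepsilon\}$ satisfies $\PP(U\notin S)\leq\varepsilon/4$, so $|S|\geq2$. The finite set
\[\Omega=\Big\{\frac{s-s'}{t-t'}:s,s'\in S,\ t,t'\in\supp W,\ t\neq t'\Big\}\]
has a non-zero element. Hence there is $\xi=(s-s')/(t-t')\in\Omega$ with $\lambda\xi\notin\Omega$. The map $(u,w)\mapsto u+\lambda\xi w$ is then injective on $S\times\supp W$, and so
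\[\theta(\lambda\xi W)\geq\II(W;U+\lambda\xi W\mid1_{U\in S})-\log2\geq\tfrac12\HH(W)-\log2.\]
On the other hand, Lemma \ref{calculus} gives
\[\theta(\lambda\xi W)\leq\|(t-t')/\lambda\|+\theta(sW-s'W)\leq2m+\|\lambda\|+2\|1\|+8f/\varepsilon.\]
Thus $\HH(W)\ll1+m+\|\lambda\|+f$, a bound which also holds for constant $W$.

For general $W$, let $J$ be the variable equal to $\lceil\|t\|\rceil$ when $W=t$. Comparison with the weights $2^{-j-1}$ gives $\HH(J)\leq(1+\E J)\log2$. Apply the preceding bound to each $(W\mid J=j)$ and average. Concavity of entropy gives $\E_j\theta(u(W\mid J=j))\leq\theta(uW)$, so
\[\HH(W)=\HH(J)+\HH(W\mid J)\ll1+\E_t\|t\|+\|\lambda\|+f.\]
The term $1$ is absorbed by \eqref{gap}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sumproduct}]
Let $X,X'$ be uniform on $V$, with $X,X',Y$ independent. Averages over $x,x',y$ refer to the laws of these variables.

We begin by ordering the coordinates. For a set $I$ of indices put $e(i\mid I)=\E_x\,p(X_i\mid X_I=x_I)$. This cannot increase when $I$ is enlarged. Starting with $I=\emptyset$, add an index $i$ with $e(i\mid I)>\varepsilon$ to $I$ for as long as one exists. Number the chosen indices $1,\dots,j$ in order, and number the rest arbitrarily. Write
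\[U_{i,x}=(X_i\mid X_{<i}=x_{<i}),\qquad W_{i,y}=(Y_i\mid Y_{<i}=y_{<i}).\]
Then $\E_xp(U_{i,x})>\varepsilon$ for $i\leq j$, and $\E_xp(U_{i,x})\leq\varepsilon$ for $i>j$. Let $\theta_{i,x}$ and $\|\cdot\|_{i,x}$ be the quantities attached to $U_{i,x}$.

For $a\in T$, the chain rule gives
\[\HH(X)+\log L\geq\HH(X-aX')\geq\sum_i\HH(X_i-a_iX_i'\mid X_{<i},X'_{<i}).\]
As $\HH(X)=\sum_i\E_x\HH(U_{i,x})$, it follows that $\sum_i\E_{x,x'}d(U_{i,x},a_iU_{i,x'})\leq\log L$. Set $\Delta_i(x)=\E_{x'}d(U_{i,x},U_{i,x'})$. Taking $a=1$, and then using the triangle inequality, we obtain
\begin{equation}\label{sum1}
\sum_i\E_x\Delta_i(x)\leq\log L,\qquad\sum_i\E_x\|a_i\|_{i,x}\leq2\log L\quad(a\in T).
\end{equation}

For fixed $x\in V$ we also have $\HH(X'+Yx)\leq\HH(X')+\log L$. Conditioning the $i$th coordinate on $(X'_{<i},Y_{<i})$ gives $\sum_i\E_{x',y}\theta_{i,x'}(x_iW_{i,y})\leq\log L$. By \eqref{triangle},
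\[\theta_{i,x}(x_iW_{i,y})\leq\theta_{i,x'}(x_iW_{i,y})+\HH(U_{i,x}-U_{i,x'})-\HH(U_{i,x}),\]
where the difference is formed from independent copies. Average over $x,x',y$ and sum over $i$. Given $x_{<i}$, the coordinate $x_i$ has the law of $U_{i,x}$, so
\begin{equation}\label{sum2}
\sum_i\E_{x,y}\,\E_{u\sim U_{i,x}}\theta_{i,x}(uW_{i,y})\leq2\log L.
\end{equation}

Let $\mu_i(x)$ be the infimum of $\|\lambda\|_{i,x}$ over $\lambda\in k_i^\times$ of infinite order. In characteristic zero, $\mu_i(x)\leq\|2\|_{i,x}\leq4\|1\|_{i,x}$. In positive characteristic, $\mu_i(x)\leq\kappa^{-1}\E_y\|y_i\|_{i,x}$. Hence \eqref{sum1} gives
\begin{equation}\label{sum3}
\sum_i\E_x\mu_i(x)\ll\kappa^{-1}\log L.
\end{equation}

Suppose $i\leq j$. Then $p(U_{i,x})\geq\varepsilon/2$ with probability at least $\varepsilon/2$. For each such $x$, Lemma \ref{thick}, averaged over $y$, gives
\[\HH(Y_i\mid Y_{<i})\ll\mu_i(x)+\E_y\|y_i\|_{i,x}+\E_y\E_{u\sim U_{i,x}}\theta_{i,x}(uW_{i,y}).\]
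The left side does not depend on $x$, and the right side is non-negative for every $x$. We may therefore average over all $x$, at the cost of a factor $2/\varepsilon$. Summing over $i\leq j$ and using \eqref{sum1}--\eqref{sum3}, we get
\begin{equation}\label{top}
\HH(Y_{\leq j})\ll\kappa^{-1}\log L.
\end{equation}

Suppose $i>j$. Then $p(U_{i,x})\leq2\varepsilon$ with probability at least $\frac12$. For each such $x$, Lemma \ref{thin} gives $\HH(U_{i,x})\leq4\Delta_i(x)$, and so by \eqref{basic}
\[\HH(X_i\mid X_{<i})=\E_{x'}\HH(U_{i,x'})\leq6\Delta_i(x).\]
Averaging and summing gives $\HH(X\mid X_{\leq j})\leq12\log L$. The projection of $V$ to the first $j$ coordinates therefore has at least $L^{-12}|V|$ elements.

Finally, fix $v\in V$ and a value of $Y_{\leq j}$. The possible values of $Yv$ form a set $F\subseteq TV$ on which the first $j$ coordinates are constant. Thus $L^{-12}|V||F|\leq|V+F|\leq L|V|$. It follows that $\HH(Yv\mid Y_{\leq j})\leq13\log L$, which together with \eqref{top} completes the proof.
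\end{proof}

\section{Proof of the main theorems}

We first identify the characters which obstruct nilpotence. Write $\Gamma'=[\Gamma,\Gamma]$. A group \emph{acts nilpotently} on a module if it acts trivially on the factors of some finite series of submodules. This property passes to submodules, quotients and tensor products. We use P.~Hall's criterion \cite[5.2.10]{robinson}: if $P\lhd H$, and both $P$ and $H/P'$ are nilpotent, then $H$ is nilpotent.

\begin{lemma}\label{characters}
Let $\Gamma$ be finitely generated, with $\Gamma'$ nilpotent. There are fields $k_1,\dots,k_r$, where $r\geq0$, homomorphisms $\chi_i:\Gamma\to k_i^\times$, and non-zero homomorphisms $\phi_i:\Gamma'\to(k_i,+)$ such that
\begin{enumerate}
\item $\phi_i(gxg^{-1})=\chi_i(g)\phi_i(x)$ for $g\in\Gamma$ and $x\in\Gamma'$;
\item if $k_i$ has positive characteristic, $\chi_i(\Gamma)$ has an element of infinite order;
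\item every finitely generated subgroup of $\Gamma_1:=\bigcap_i\ker\chi_i$ is finite-by-nilpotent.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $P=\Gamma'$. Under conjugation, $M=P/P'$ is a module over the commutative Noetherian ring $\Lambda=\Z[\Gamma/P]$. It is finitely generated, by the commutators of a finite generating set of $\Gamma$. Consider the finitely many primes minimal over the annihilator of $M$. Some power of their product annihilates $M$. Let $\mathfrak p_1,\dots,\mathfrak p_r$ be those of infinite index in $\Lambda$, let $k_i$ be the fraction field of $\Lambda/\mathfrak p_i$, and let $\chi_i$ be the natural map.

By Nakayama's lemma $M\otimes_\Lambda k_i\neq0$. A non-zero linear functional on this space gives a non-zero $\phi_i$ satisfying (1). A field of positive characteristic generated by finitely many roots of unity is finite, which gives (2).

Let $\mathfrak a$ be the ideal generated by the elements $g-1$ with $g\in\Gamma_1/P$. It lies in every $\mathfrak p_i$. For large $s$, the finitely generated module $F=\mathfrak a^sM$ is therefore annihilated by a product of ideals of finite index, and so is finite. The group $\Gamma_1$ acts nilpotently on $M/F$. The centraliser of $F$ in $\Gamma_1$ has finite index, contains $P$, and acts nilpotently on $M$. By Hall's criterion it is nilpotent, so $\Gamma_1$ is virtually nilpotent.

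Let $\gamma_j$ denote the lower central series of $P$, and let $P_j$ be the preimage in $P$ of the torsion subgroup of $P/\gamma_j$. These characteristic subgroups descend from $P$ to the torsion subgroup $\tau$ of $P$. Each $P_j/P_{j+1}$ is torsion-free abelian and embeds equivariantly in $(\gamma_j/\gamma_{j+1})\otimes\Q$, which is a quotient of $(M\otimes\Q)^{\otimes j}$. Since $F$ is finite, $\Gamma_1$ acts nilpotently on $M\otimes\Q$, and hence on each $P_j/P_{j+1}$. As $\Gamma_1/P$ is abelian, $\Gamma_1/\tau$ is nilpotent.

A finitely generated $N\leq\Gamma_1$ is virtually nilpotent, so all its subgroups are finitely generated. Thus $N\cap\tau$ is a finitely generated nilpotent torsion group, and is finite. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{abstract}]
Take $B\subseteq A^2$ from Lemma \ref{nonconc}, and apply Lemma \ref{characters} to $\Gamma=\langle B\rangle$. Put $\chi=(\chi_i)$ and $\phi=(\phi_i)$, with values in $R=\prod_ik_i$. Let $b,b'$ be independent and uniform on $B$, and put $Y=\chi(b)$. We claim that
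\begin{equation}\label{entropyY}
\HH(Y)\ll\log K.
\end{equation}

We may assume $r\geq1$. Let $T=\chi(B)$ and $V=\phi(A^8\cap\Gamma')$. By Lemma \ref{characters}(1) we have $V+TV\subseteq\phi(A^{20}\cap\Gamma')$, so Lemma \ref{intersect}(1) gives $|V+TV|\leq K^{19}|V|$. If $k_i$ has positive characteristic, the elements $g$ for which $\chi_i(g)$ has finite order form a proper subgroup of $\Gamma$. Hence $Y_i$ has infinite order with probability at least $\kappa_0$. Proposition \ref{sumproduct} now shows that
\begin{equation}\label{supports}
\HH(Y_{S(v)})=\HH(Yv)\ll\log K\qquad(v\in V),
\end{equation}
where $S(v)=\{i:v_i\neq0\}$.

For each $i$, the subgroup $\ker\phi_i$ is normal in $\Gamma$ and properly contained in $\Gamma'$. The quotient $\Gamma/\ker\phi_i$ is thus non-abelian, and its centre is a proper subgroup. So with probability at least $\kappa_0$ the image of $b$ is not central. Given such a $b$, with probability at least $\kappa_0$ the image of $b'$ lies outside its centraliser. Consequently the random vector $\phi([b,b'])\in V$ has non-zero $i$th coordinate with probability at least $\kappa_0^2$. Let $v$ be a copy of this vector, independent of $Y$. Shearer's inequality and \eqref{supports} give $\kappa_0^2\HH(Y)\leq\E_v\HH(Y_{S(v)})\ll\log K$, proving \eqref{entropyY}.

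Some value of $Y$ has probability at least $e^{-\HH(Y)}$. Hence some coset of $\Gamma_1=\ker\chi$ contains at least $K^{-C}|A|$ elements of $A^2$. By Lemma \ref{intersect}, $A^2\cap\Gamma_1$ is a $K^3$-approximate group of size at least $K^{-C}|A|$. Applying Lemma \ref{betti} to it, we find a finitely generated $N\leq\Gamma_1$ with $b_1(N)\leq72\log_2K$, a left coset of which contains at least $K^{-C}|A|$ elements of $A^2$. Lemma \ref{intersect}(2) gives the covering.

By Lemma \ref{characters}(3), some term of the lower central series of $N$ is a finite subgroup of $[G,G]$. This term is trivial if $[G,G]$ is torsion-free.
\end{proof}

To pass to general solvable linear groups we need Mal'cev's theorem with an exponential bound. We include the short deduction from known results on finite groups.

\begin{lemma}[Quantitative Mal'cev theorem]\label{malcev}
A solvable group $G\leq\GL_n(\C)$ has a subgroup of index at most $C^n$ which is conjugate into $\Upp_n(\C)$.
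\end{lemma}

\begin{proof}
A subgroup is triangularisable if it is so on each $G$-composition factor of $\C^n$. We may therefore assume that $G$ is irreducible, and also Zariski-closed. By the theorems of Clifford and Lie--Kolchin, the identity component $G^\circ$ is diagonalisable. Its weight spaces $V_1,\dots,V_m$ are permuted by $G$. A solvable subgroup of $S_m$ has order at most $24^{(m-1)/3}$ \cite{dixon}, which bounds the index of the kernel $G_1$ of this action.

The image of $G_1$ in $\GL(V_j)$ is finite modulo scalars, so it lies in $\C^\times F_j$ for a finite solvable group $F_j\leq\operatorname{SL}(V_j)$. By Dornhoff's theorem \cite{dornhoff}, $F_j$ has an abelian subgroup of index at most $C^{\dim V_j}$. Hence $G_1$ has an abelian subgroup of index at most $C^n$, and abelian groups are triangularisable.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{main}]
Let $G_0\leq G$ be triangularisable of index $m\leq C^n$, taking $G_0=G$ if $G\leq\Upp_n(\C)$. Then $[G_0,G_0]$ is unipotent, hence nilpotent and torsion-free. The $K^3$-approximate group $A^2\cap G_0$ has at least $|A|/m$ elements. Theorem \ref{abstract} gives a finitely generated nilpotent $N\leq G_0$ with $b_1(N)\ll\log K$, a left coset of which contains at least $|A|/(mK^C)$ elements of $A^2$. Lemma \ref{intersect} now gives (1).

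The Zariski closure of a nilpotent subgroup of $\Upp_n(\C)$ is the direct product of an abelian group and a unipotent group \cite[proof of Proposition 3.2]{bg}. So $N$ has step at most $\max(1,n-1)$.
\end{proof}

\section{Non-solvable groups}

It remains to prove Theorem \ref{general}. We again prove an entropy estimate in a single factor and sum it over the factors. This time additive constants are harmless. We use the following three results.

\begin{itemize}
\item[(a)] If $F$ is a finite non-empty subset of a group and $|FF^{-1}|\leq K|F|$, then $F$ is covered by $K^C$ left translates of a $K^C$-approximate group \cite[Theorem 4.6]{tao-product}.
\item[(b)] A $K$-approximate subgroup of $\GL_d(\C)$ is covered by $K^{C_d}$ left cosets of a nilpotent group \cite[Theorem 2.5]{bgt-linear}.
\item[(c)] A virtually solvable subgroup of $\GL_n(\C)$ has a solvable subgroup of index $O_n(1)$ (Platonov; see \cite[Chapter 10]{wehrfritz}).
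\end{itemize}

If $U,U'$ are independent variables in a group and $P$ is any subgroup, then the random cosets $UP$ and $PU'$ satisfy
\begin{equation}\label{transfer}
|\HH(UP)-\HH(PU')|\leq2D(U,U').
\end{equation}
Indeed, $UU'$ and $PU'$ together determine $UP$, so
\[\HH(UU')\geq\HH(UP)+\HH(UU'\mid UP,PU')\geq\HH(UP)+\HH(U')-\HH(PU').\]
With \eqref{basic} this gives one half of \eqref{transfer}, and the other half is symmetric.

\begin{lemma}[An almost fixed line]\label{line}
If $U,U'$ take values in $\GL_d(\C)$ and $D(U,U')\leq\delta$, then there is a line $\ell\leq\C^d$ with $\HH(U\ell)\ll_d1+\delta$.
\end{lemma}

\begin{proof}
Take $U,U'$ independent and put $Z=UU'$. We have $\E_{u\sim U}\KL(uU'\,\|\,Z)=\HH(Z)-\HH(U')\leq2\delta$. Let $F$ be the set of $u\in\supp U$ with $\KL(uU'\,\|\,Z)\leq4\delta$, so that $q:=\PP(U\in F)\geq\frac12$. Every $F$-valued $W$ independent of $U'$ satisfies
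\begin{equation}\label{anyW}
\HH(WU')-\HH(U')\leq\E_{w\sim W}\KL(wU'\,\|\,Z)\leq4\delta.
\end{equation}
Comparing the inequalities
\begin{align*}
\HH(Z)&\geq q\HH(U')+(1-q)\HH(U\mid U\notin F),\\
\HH(U)&\leq\log2+q\log|F|+(1-q)\HH(U\mid U\notin F)
\end{align*}
gives $\HH(U')\leq\log|F|+4\delta+2\log2$.

Choose an element of $FF^{-1}$ uniformly, independently of $U'$, and write it as $W_1W_2^{-1}$ with $W_1,W_2\in F$ by a fixed rule. The pair $(W_1U',W_2U')$ determines this element and then $U'$. So \eqref{anyW} gives
\[\log|FF^{-1}|\leq\HH(U')+8\delta\leq\log|F|+O(1+\delta).\]
By (a), (b) and Lemma \ref{malcev}, there is a line $\ell$ with $\log|F\ell|\ll_d1+\delta$. Let $P$ be its stabiliser and let $W$ be uniform on $F$. By \eqref{anyW} and the lower bound on $|F|$, we have $D(W,U')\ll1+\delta$. Two applications of \eqref{transfer} give $\HH(UP)\leq\HH(WP)+O(1+\delta)\ll_d1+\delta$.
\end{proof}

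\begin{lemma}[Growth in one simple factor]\label{simple}
Let $S$ be a connected simple complex algebraic group of adjoint type and dimension at most $\rho$. Let $g$ be a random element which lies in any given left coset of a proper Zariski-closed subgroup with probability at most $\frac14$. Then for all $S$-valued $U,U'$,
\[\HH(U)\ll_\rho1+\E_gD(Ug,U').\]
\end{lemma}

\begin{proof}
The group $S$ acts faithfully and irreducibly on its Lie algebra, and all lines below lie in that space. Put $\delta=\E_gD(Ug,U')$, and let $\Sigma_0$ be the set of values of $g$ with $D(Ug,U')\leq2\delta$. It has probability at least $\frac12$. Since a right coset is a left coset of a conjugate subgroup, $\Sigma=\Sigma_0\Sigma_0^{-1}$ generates a Zariski-dense subgroup of $S$.

Applying \eqref{transfer} to the stabiliser of a line $\ell$ shows that $|\HH(Ug_1\ell)-\HH(Ug_2\ell)|\leq8\delta$ for $g_1,g_2\in\Sigma_0$. Thus $\HH(U\sigma\ell)\leq\HH(U\ell)+8\delta$ for all $\sigma\in\Sigma$ and all $\ell$. Lemma \ref{line}, applied to $Ug_1$ and $U'$, gives a line $\ell_0$ with $\HH(U\ell_0)\ll_\rho1+\delta$. A bound of the same form therefore holds for every line in $\Sigma^\rho\ell_0$.

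Let $P_m$ be the subgroup stabilising each line in $\Sigma^m\ell_0$. Then $P_{m+1}=\bigcap_{\sigma\in\Sigma}\sigma P_m\sigma^{-1}\leq P_m$, and $P_0\neq S$. If $\dim P_{m+1}=\dim P_m$, then $P_m^\circ$ is normalised by $\Sigma$, hence by $S$, and so is trivial. It follows that $P_\rho$ is finite.

Choosing lines one at a time so that the dimension of their common stabiliser drops, we find $\ell_1,\dots,\ell_t\in\Sigma^\rho\ell_0$, with $t\leq\rho$, whose common stabiliser is finite. There are finitely many possibilities for $S$ up to isomorphism, so by B\'ezout's theorem this stabiliser has order $O_\rho(1)$. Hence $\HH(U)\leq\sum_j\HH(U\ell_j)+O_\rho(1)\ll_\rho1+\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By the dimension of a linear group we mean that of its Zariski closure. Let $m=m(n)$ bound the number of components of $\operatorname{Aut}(\mathfrak s)$ for all complex semisimple Lie algebras $\mathfrak s$ of dimension at most $n^2$, and put $M=(8m)^4$. Choose a non-empty $B\subseteq A$ maximising
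\[E(B)\,|B|^{-5/2}M^{-\dim\langle B^{-1}B\rangle}.\]
As in Lemma \ref{nonconc}, $|B|\gg_nK^{-2}|A|$. Translate $B$ on the left so that $1\in B$. Then $B^{-1}B\subseteq A^2$, and $\Gamma:=\langle B\rangle=\langle B^{-1}B\rangle$.

Suppose a proportion $\alpha$ of $B$ lies in a left coset of a subgroup of $\Gamma$ of smaller dimension. By \eqref{holder}, $E(\cdot)^{1/4}$ is subadditive on disjoint unions. Maximality therefore gives
\[1\leq(1-\alpha)^{5/8}+M^{-1/4}\alpha^{5/8}\leq1-\tfrac58\alpha+\tfrac1{8m},\]
and so
\begin{equation}\label{smallcosets}
\alpha\leq1/(4m).
\end{equation}

Let $\mathbf G$ be the Zariski closure of $\Gamma$, and let $\mathfrak s=\mathfrak s_1\oplus\dots\oplus\mathfrak s_r$ be its Lie algebra modulo the radical, written as a sum of simple ideals. By Levi's theorem each $\mathfrak s_i$ embeds in $\mathfrak g$, and hence in a simple factor of $\mathfrak g/\rad\mathfrak g$. Thus $\dim\mathfrak s_i\leq\rho$. The adjoint action $\pi:\mathbf G\to\operatorname{Aut}(\mathfrak s)$ has virtually solvable kernel. It maps $\mathbf G^\circ$ onto $\operatorname{Aut}(\mathfrak s)^\circ=S_1\times\dots\times S_r$, where $S_i$ is the adjoint group of $\mathfrak s_i$.

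Let $\Gamma_0$ be the preimage of this product in $\Gamma$; it has index at most $m$. Choose $b_0\in B$ such that $B_0=b_0^{-1}B\cap\Gamma_0\subseteq A^2$ has at least $|B|/m$ elements. Let $g=(g_1,\dots,g_r)$ be the image under $\pi$ of a uniform element of $B_0$. The preimage in $\Gamma_0$ of a proper closed subgroup of $S_i$ has smaller dimension than $\Gamma$. By \eqref{smallcosets}, each $g_i$ therefore satisfies the hypothesis of Lemma \ref{simple}.

The set $A_0=\pi(A^2\cap\Gamma_0)$ is a $K^3$-approximate group containing $\pi(B_0)$. Let $X,X'$ be independent and uniform on $A_0$, and put $U_{i,x}=(X_i\mid X_{<i}=x_{<i})$. For each value of $g$, the chain rule gives
\[\sum_i\E_{x,x'}D(U_{i,x}g_i,U_{i,x'})\leq\HH(XgX')-\HH(X)\leq6\log K.\]
Averaging over $g$ and applying Lemma \ref{simple}, we obtain
\[\log|A_0|=\sum_i\E_x\HH(U_{i,x})\ll_\rho r+\log K.\]
We have $r\leq n^2$ and may assume $\rho\leq n^2$, so $|A_0|\leq C_nK^{C_\rho}$.

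By the pigeonhole principle and (c), there is a solvable group $H\leq\Gamma\cap\ker\pi$, a left coset of which contains at least $|A|/(C_nK^{C_\rho})$ elements of $B_0\subseteq A^2$. By Lemma \ref{intersect}, $A^2\cap H$ is a $K^3$-approximate group of size at least $|A|/(C_nK^{C_\rho})$. Theorem \ref{main}, applied to this set, supplies $N$, and a final application of Lemma \ref{intersect}(2) gives the covering and control of $A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bkt} J.~Bourgain, N.~Katz and T.~Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. \textbf{14} (2004).

\bibitem{bg} E.~Breuillard and B.~Green, \emph{Approximate groups, II: the solvable linear case}, Q. J. Math. \textbf{62} (2011).

\bibitem{bgt-linear} E.~Breuillard, B.~Green and T.~Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. \textbf{21} (2011).

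\bibitem{bgt-structure} E.~Breuillard, B.~Green and T.~Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES \textbf{116} (2012).

\bibitem{chang} M.-C.~Chang, \emph{A sum-product theorem in semi-simple commutative Banach algebras}, J. Funct. Anal. \textbf{212} (2004).

\bibitem{cgfs} F.~Chung, R.~Graham, P.~Frankl and J.~Shearer, \emph{Some intersection theorems for ordered sets and graphs}, J. Combin. Theory Ser. A \textbf{43} (1986).

\bibitem{dixon} J.~D.~Dixon, \emph{The Fitting subgroup of a linear solvable group}, J. Austral. Math. Soc. \textbf{7} (1967).

\bibitem{dornhoff} L.~Dornhoff, \emph{Jordan's theorem for solvable groups}, Proc. Amer. Math. Soc. \textbf{24} (1970).

\bibitem{emps} S.~Eberhard, B.~Murphy, L.~Pyber and E.~Szab\'o, \emph{Growth in linear groups}, arXiv:2107.06674.

\bibitem{gh} N.~Gill and H.~A.~Helfgott, \emph{Growth in solvable subgroups of $\GL_r(\Z/p\Z)$}, arXiv:1008.5264.

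\bibitem{ggmt} W.~T.~Gowers, B.~Green, F.~Manners and T.~Tao, \emph{On a conjecture of Marton}, Ann. of Math. \textbf{201} (2025); arXiv:2311.05762.

\bibitem{gmt} B.~Green, F.~Manners and T.~Tao, \emph{Sumsets and entropy revisited}, arXiv:2306.13403.

\bibitem{helfgott} H.~A.~Helfgott, \emph{Growth in $\operatorname{SL}_3(\Z/p\Z)$}, J. Eur. Math. Soc. \textbf{13} (2011).

\bibitem{petridis} G.~Petridis, \emph{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica \textbf{32} (2012).

\bibitem{ps} L.~Pyber and E.~Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem{robinson} D.~J.~S.~Robinson, \emph{A course in the theory of groups}, 2nd ed., Springer, 1996.

\bibitem{shkredov} I.~D.~Shkredov, \emph{On sets with small doubling property}, Math. Notes \textbf{84} (2008).

\bibitem{tao-product} T.~Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica \textbf{28} (2008).

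\bibitem{tao-solvable} T.~Tao, \emph{Freiman's theorem for solvable groups}, Contrib. Discrete Math. \textbf{5} (2010).

\bibitem{wehrfritz} B.~A.~F.~Wehrfritz, \emph{Infinite linear groups}, Springer, 1973.

\end{thebibliography}
\end{document}
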